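\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{babel}

\newcommand\cO{{\mathcal O}}
\newcommand\cI{{\mathcal I}}
\newcommand\cM{{\mathcal M}}
\newcommand\bC{{\mathbb C}}
\newcommand\bR{{\mathbb R}}
\newcommand\bP{{\mathbb P}}
\let\ep=\varepsilon
\let\wh=\widehat

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Convergence of formal maps]{Convergence of Formal Maps\\ along Compact Analytic Sets\\ and Algebraicity of Formal Germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\noindent Let $X$ be a reduced complex space and let $A\subset X$ be a compact, nowhere dense analytic subset with ideal sheaf $\cI$. A \emph{formal map along $A$} to a complex space $Z$ is a compatible sequence of holomorphic maps $(A,\cO_X/\cI^k)\to Z$, $k\geq 1$. It \emph{converges} if it is induced by a holomorphic map defined near $A$. This article has three goals. The first is to solve the following problem, whose study for submanifolds goes back to Nirenberg--Spencer \cite{NS} and Griffiths \cite{Gri}.

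\begin{problem}\label{prob}
Assume that $A$ is positively embedded in $X$, for instance that it is a local complete intersection with ample normal bundle in a normal space. Does every formal map along $A$ converge? In particular, does the formal principle hold, i.e.\ is the germ $(X,A)$ determined by its formal completion?
\end{problem}

\noindent For negatively embedded sets the formal principle is known in great generality \cite{Gra62,HR,Art}, and it can fail when the normal bundle is flat \cite{Arn}. On the positive side, the results known to us are of three kinds. Griffiths \cite{Gri} and Commichau--Grauert \cite{CG} treat formal isomorphisms when $X$ and $A$ are smooth, under curvature conditions on the normal bundle. The theorems of Hirschowitz \cite{Hir}, Steinbi\ss\ \cite{Ste}, Hwang \cite{Hw} and Hong--Hwang \cite{HH} require many deformations inside $X$. Finally, Hartshorne \cite{Har} and Gieseker \cite{Gie} work in the algebraic category. None of these covers a singular set which does not move, inside an arbitrary analytic germ.

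\medskip

We solve Problem \ref{prob} under a numerical hypothesis which is much weaker than ampleness. By a \emph{log resolution} of $(X,A)$ we mean a proper modification $\pi:Y\to X$, defined over a neighborhood of $A$, such that $Y$ is smooth and $E=\pi^{-1}(A)$ is a simple normal crossing (snc) divisor. We write ``psef'' for pseudo-effective.

\begin{defn}\label{concave}
The set $A$ is \emph{numerically concave} in $X$ if it has a log resolution, with $E=E_1\cup\dots\cup E_s$, for which there is no nonzero effective $\bR$-divisor $D=\sum d_iE_i$ such that
\begin{equation}\label{antipsef}
-D|_{E_i}\ \text{ is psef for every } i.
\end{equation}
\end{defn}

\begin{theorem}\label{main}
If $A$ is numerically concave in $X$, then every formal map along $A$, to any complex space, converges. In particular, every formal isomorphism from $(X,A)$ to another pair $(X',A')$ is induced by a biholomorphism of germs.
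\end{theorem}

\begin{cor}\label{cases}
The set $A$ is numerically concave, and hence all formal maps along $A$ converge, in each of the following cases.
\begin{itemize}
\item[(a)] $X$ is normal, and $A$ is the support of a local complete intersection without isolated points whose normal bundle is ample.
\item[(b)] $X$ is smooth, and $A$ is a connected submanifold whose conormal bundle is not psef.
\item[(c)] $X$ is a smooth surface, and $A$ is a connected curve whose intersection matrix is not negative semi-definite.
\end{itemize}
\end{cor}

\noindent No K\"ahler hypothesis is made. Since the target is arbitrary, the result applies equally to formal sections and formal isomorphisms of holomorphic bundles, and to formal retractions onto $A$. Note that in (c) every component of $A$ may be exceptional, as for two $(-2)$-curves meeting in three points. Combining (c) with \cite{Gra62,HR}, we see that the formal principle for a connected curve in a surface can fail only if the intersection matrix is negative semi-definite and degenerate.

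For formal \emph{isomorphisms}, case (b) can also be deduced from \cite{CG}, by blowing up $A$ and applying Lamari's duality \cite{Lam}. We know of no such reduction when $E$ has several components.

\medskip

\noindent Our second goal is to show that the conditions in (b) and (c) cannot be weakened, as long as all targets are allowed.

\begin{theorem}\label{sharp}
\begin{itemize}
\item[(1)] Let $N$ be a vector bundle on a projective manifold $A$. If $N^*$ is psef, then there is a divergent formal map along the zero section of $N$.
\item[(2)] Let $A$ be a connected compact curve in a smooth surface. If its intersection matrix is negative semi-definite, then there is a divergent formal map along $A$.
\end{itemize}
\end{theorem}

\medskip

\noindent The third goal concerns algebraicity. In projective varieties, the criteria of Hartshorne \cite{Har}, Bost \cite{Bos} and Bogomolov--McQuillan \cite{BM} apply to formal germs. Their K\"ahler counterpart, due to Ou \cite{Ou} (see also Cao--P\u aun \cite{CP}), is proved by restricting plurisubharmonic functions to the germ, and so it needs the germ to be analytic. We remove this restriction for germs along a compact submanifold.

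\begin{theorem}\label{germs}
Let $A$ be a compact connected submanifold of a complex manifold $X$, and let $\wh S$ be a formal submanifold of $X$ along $A$, with $\dim\wh S>\dim A$. If the conormal bundle $N^*_{A/\wh S}$ is not psef, then $\wh S$ converges. If moreover $X$ is compact K\"ahler, then $\wh S$ is contained in a closed analytic subset of $X$ of dimension $\dim \wh S$.
\end{theorem}

\medskip

\noindent We now describe the proofs.

Suppose first that $A$ is a smooth hypersurface, and expand a divergent formal map locally as $\sum f_k(z)w^k$, where $A=\{w=0\}$. We divide $f_k$ by a normalizing factor which is the same in all charts, and we take the upper limit of $\frac1k\log$ of the quotient. This gives a psh function $u(z)$. A change of chart mixes $f_k$ with the earlier coefficients in a nonlinear way. However, the normalizing factor grows faster than any exponential, precisely because the series diverges, and we show that only the linear part of the change survives in the limit (Lemma \ref{key}). The functions $u$ therefore define a semipositive singular metric on the conormal bundle. For a single power series, psh functions of this kind are a classical tool, cf.\ Lelong \cite{Lel} and Levenberg--Molzon \cite{LM}.

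In the snc case we give arbitrary positive weights to the components, and we select a component on which the weighted divergence is fastest. The corresponding current has large Lelong numbers along the neighboring components (Proposition \ref{weights}). The Knaster--Kuratowski--Mazurkiewicz lemma then provides one system of weights which works for all components at once. Along the way we find that convergence at one point of $E$ propagates to its whole connected component; a phenomenon of this type appears, for exceptional curves, in the work of Mattei--Moussu \cite{MM}.

The algebraicity statements use Ou's construction of quasi-psh functions with large Lelong numbers along a Zariski dense germ, which we recall as Theorem \ref{ou}.

\section{A Few Preliminary Facts}

We normalize $dd^c$ so that $dd^c\log|z|$ is the Dirac mass on $\bC$. Cohomology classes are taken in Bott--Chern cohomology, and a class is psef if it contains a closed positive current. On a point, every class is psef. For a vector bundle $N$ we denote by $\bP(N^*)$ the bundle of lines in $N$, and we call $N^*$ psef if $\cO_{\bP(N^*)}(1)$ is psef. The next proposition gathers standard results, for which we refer to \cite{Dem} and \cite{Gau}.

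\begin{proposition}\label{facts}
The following statements hold.
\begin{itemize}
\item[(i)] A compact connected complex manifold carries a Gauduchon metric, for which the mass of a closed positive $(1,1)$-current depends only on its class. Hence the psef cone is closed, Lelong numbers of positive currents are bounded when their classes are bounded, and $-R$ is not psef if $R$ is a nonzero effective $\bR$-divisor.
\smallskip
\item[(ii)] {\rm (Siu)} If a closed positive $(1,1)$-current $T$ has generic Lelong number at least $c_j$ along distinct prime divisors $\Gamma_j$, then $T-\sum c_j[\Gamma_j]\geq 0$.
\smallskip
\item[(iii)] If the local potentials of $T$ are not identically $-\infty$ on a connected submanifold, then $T$ restricts to a closed positive current in the restricted class. Lelong numbers do not decrease under restriction.
\smallskip
\item[(iv)] {\rm (Hartogs)} Let $v_k$ be psh functions on a domain, possibly $\equiv-\infty$, which are locally uniformly bounded above. Then $v=(\limsup v_k)^*$ is psh or $\equiv-\infty$. If $v<c$ on a compact set, then $v_k<c$ on that set for all large $k$.
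\end{itemize}
\end{proposition}

\begin{lemma}\label{kkm}\cite{KKM}
Let $C_1,\dots,C_s$ be closed subsets of the simplex with vertices $e_1,\dots,e_s$. Assume that for every nonempty $J\subset\{1,\dots,s\}$, the face spanned by $(e_j)_{j\in J}$ is contained in $\bigcup_{j\in J}C_j$. Then $C_1\cap\dots\cap C_s\neq\emptyset$.
\end{lemma}

\begin{lemma}\label{support}
If an effective $\bR$-divisor $D=\sum d_iE_i$ satisfies \eqref{antipsef}, then its support is a union of connected components of $E$.
\end{lemma}

\begin{proof}
If $d_i=0$, then $D|_{E_i}$ is effective, so it is zero by Proposition \ref{facts}(i). Thus $d_j=0$ whenever $E_j$ meets $E_i$.
\end{proof}

Let $F$ be a formal map along an snc divisor $E$ in a manifold $Y$. After embedding the target locally in some $\bC^p$, we can speak of the Taylor series of $F$ at $y\in E$. We say that $F$ \emph{converges at $y$} if this series converges, and that it \emph{diverges at $y$} otherwise. The following standard reduction is proved in the Appendix.

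\begin{lemma}\label{descent}
Let $\pi:Y\to X$ be a log resolution of $(X,A)$ and let $F$ be a formal map along $A$. If $F\circ\pi$ converges at every point of $E$, then $F$ converges.
\end{lemma}

\section{The positive current attached to a divergent series}

\noindent The following setup covers both formal maps and formal submanifolds. Let $H$ be a compact connected complex manifold and let $N$ be a line bundle on $H$. A \emph{formal atlas} on $(H,N)$ consists of the data (A1) and (A2) below, subject to the condition (A3).
\begin{enumerate}
\item[(A1)] A finite cover of $H$ by connected open sets $U_a$, with coordinates $z_a$ on $U_a$ and a linear fiber coordinate $w_a$ on $N|_{U_a}$. We write $w_b=\kappa_{ba}w_a$.
\smallskip
\item[(A2)] Formal series $f_a(z,w)=\sum_{k\geq0}f_{a,k}(z)w^k$, whose coefficients $f_{a,k}:U_a\to\bC^{p_a}$ are holomorphic.
\smallskip
\item[(A3)] For all $a,b$ and all $x\in U_a\cap U_b$ there is a germ of holomorphic map $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ at $(z_a(x),0,f_{a,0}(x))$ such that the formal series $\Phi_j^f:=\Phi_j(z,w,f_a(z,w))$ at $(z_a(x),0)$ satisfy
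\begin{equation}\label{atlas}
\Phi_1^f=z_b(z)+O(w),\quad \Phi_2^f=\kappa_{ba}(z)w+O(w^2),\quad \Phi_3^f=f_b(\Phi_1^f,\Phi_2^f).
\end{equation}
\end{enumerate}
In other words, the formal graphs of the $f_a$ correspond to one another under convergent maps. We use the maximum norm on $\bC^p$.

\medskip

Fix a nondecreasing sequence $(\lambda_k)_{k\geq2}$ with $\lambda_k\geq1$ and $\lambda_k\to\infty$. For $x\in U_a$, let $u_a(x)\in[-\infty,+\infty]$ be the infimum of the real numbers $c$ for which there are a neighborhood $W$ of $x$ and a constant $C$ such that
\begin{equation}\label{type}
|f_{a,k}|\leq C\lambda_k^{k-2}e^{ck}\qquad\text{on $W$, for all $k\geq2$.}
\end{equation}
The function $u_a$ is upper semicontinuous. We call it the \emph{indicator} of $f_a$.

\begin{lemma}\label{key}
On $U_a\cap U_b$ we have $u_b=u_a-\log|\kappa_{ba}|$.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the inequality $\leq$. Fix $x\in U_a\cap U_b$ and $\ep>0$, and assume that \eqref{type} holds. We write $f=f_a$, $f_l=f_{a,l}$ and $\kappa=\kappa_{ba}$. All constants below are independent of $k$.

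\medskip

\noindent $\bullet$ {\bf Step one.} \emph{The truncations of $f$ are uniformly close to its linear part on thin tubes.} Set
\[
P_k(z,w)=\sum_{l\leq k}f_l(z)w^l,\qquad \rho_k=\lambda_k^{-1}e^{-c-\ep}.
\]
Note that $\rho_k\to0$. Since $\lambda_l\leq\lambda_k$ for $l\leq k$, for $z\in W$ and $|w|\leq\rho_k$ we have
\begin{equation}\label{trunc}
|P_k-f_0-f_1w|\leq |w|^2\sum_{l=2}^kC\lambda_l^{l-2}e^{cl}\rho_k^{l-2}\leq \frac{Ce^{2c}}{1-e^{-\ep}}\,|w|^2 .
\end{equation}

\medskip

\noindent $\bullet$ {\bf Step two.} \emph{After rescaling, the change of chart becomes linear in the limit.} Consider the holomorphic germ
\[
R=\Phi_3-f_{b,0}(\Phi_1)-f_{b,1}(\Phi_1)\,\Phi_2 .
\]
By \eqref{atlas} we have the formal identity
\begin{equation}\label{rem}
R(z,w,f(z,w))=\sum_{l\geq2}f_{b,l}(\Phi_1^f)\,(\Phi_2^f)^l .
\end{equation}
Shrink $W$ so that $(z,0,f_0(z))$ stays in a compact subset of the domain of $\Phi$ and $R$ for $z\in W$, and so that $W$ is connected and contained in $U_b$. As $f\equiv f_0+f_1w$ modulo $w^2$, the values of $\Phi_1,\Phi_2,R$ at $(z,w,f_0+f_1w)$ are respectively $z_b+O(w)$, $\kappa w+O(w^2)$ and $O(w^2)$. The functions $\Phi$ and $R$ are locally Lipschitz. It follows from \eqref{trunc} that, for $k$ large,
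\begin{equation}\label{unif}
\begin{gathered}
|\Phi_1(z,w,P_k)-z_b|\leq C_1|w|,\qquad |\Phi_2(z,w,P_k)-\kappa w|\leq C_1|w|^2,\\
|R(z,w,P_k)|\leq C_1|w|^2
\end{gathered}
\end{equation}
on $W\times\{|w|\leq\rho_k\}$.

Let $\Psi_k(z,w)=(z',w')$ be the map with components $\Phi_1(z,w,P_k)$ and $\Phi_2(z,w,P_k)$. In the variables $t=w/\rho_k$ and $t'=w'/\rho_k$, the estimates \eqref{unif} show that $\Psi_k$ converges uniformly on $W\times\{|t|<1\}$ to the injective map $(z,t)\mapsto(z_b(z),\kappa(z)t)$. Choose a connected neighborhood $W'\Subset W$ of $x$ such that $|\kappa|>e^{-\ep}|\kappa(x)|$ on $\overline{W'}$. The compact set
\[
z_b(\overline{W'})\times\{|t'|\leq e^{-\ep}|\kappa(x)|\}
\]
lies in the image of the limit map. Hence, for $k$ large, $\Psi_k$ is injective on a fixed neighborhood of the preimage of this set under the limit map, and has a holomorphic inverse near the set itself. In the original variables, $\Psi_k^{-1}$ is defined near
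\[
z_b(\overline{W'})\times\{|w'|\leq\rho_k'\},\qquad \rho_k':=e^{-\ep}|\kappa(x)|\rho_k,
\]
and it sends $(z_b(x),0)$ to $(z_a(x),0)$.

\medskip

\noindent $\bullet$ {\bf Step three.} \emph{The Cauchy estimate.} The holomorphic function
\[
Q_k=R(z,w,P_k(z,w))\circ\Psi_k^{-1}
\]
is bounded by $C_1\rho_k^2$. We have $P_k\equiv f$ modulo $w^{k+1}$, and $\Psi_k$ is a local biholomorphism at $(z_a(x),0)$ which pulls back the ideal $(w')$ to $(w)$. So \eqref{rem} gives
\[
Q_k\equiv\sum_{l\geq2}f_{b,l}(z')\,w'^{\,l}\mod w'^{\,k+1}
\]
at $(z_b(x),0)$. By the identity theorem, the coefficient of $w'^{\,k}$ in $Q_k$ equals $f_{b,k}$ on all of $W'$. Therefore
\[
|f_{b,k}|\leq C_1\rho_k^2\,\rho_k'^{\,-k}=C_1\lambda_k^{k-2}\,e^{(c+\ep)(k-2)+\ep k}\,|\kappa(x)|^{-k}\qquad\text{on }W'
\]
for $k$ large. The remaining values of $k$ are absorbed by increasing the constant. Thus $u_b(x)\leq c+2\ep-\log|\kappa(x)|$, which proves the lemma.
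\end{proof}

Now let $K_a\subset U_a$ be compact sets whose interiors cover $H$, and put
\[
m_k=\max_a\,\sup_{K_a}|f_{a,k}| .
\]

\begin{proposition}\label{current}
Assume that $m_k\leq\lambda_k^{k-2}$ for all $k\geq3$, with equality for infinitely many $k$. Then every $u_a$ is psh and not identically $-\infty$, and
\begin{equation}\label{limsup}
u_a=\Big(\limsup_{k\to\infty}\frac1k\log\frac{|f_{a,k}|}{\lambda_k^{k-2}}\Big)^* .
\end{equation}
The currents $dd^cu_a$ glue to a closed positive current in $c_1(N^*)$.
\end{proposition}

\begin{proof}
We have $u_a\leq0$ on the interior of $K_a$. By Lemma \ref{key}, all the indicators are then $<+\infty$ everywhere. This means that the psh functions inside the upper limit in \eqref{limsup} are locally uniformly bounded above on $U_a$. So the right-hand side of \eqref{limsup} is psh or $\equiv-\infty$. It is at most $u_a$ because $u_a$ is upper semicontinuous, and at least $u_a$ by Proposition \ref{facts}(iv).

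Suppose that one of the $u_a$ is identically $-\infty$. Then so are all of them, by Lemma \ref{key} and the connectedness of $H$ and of the $U_a$. Covering the $K_a$ by finitely many sets on which \eqref{type} holds with $c=-1$, we get $m_k\leq Ce^{-k}\lambda_k^{k-2}$. This contradicts the hypothesis.

Finally, Lemma \ref{key} says that $u_a+\log|w_a|$ is a well-defined function on the total space of $N$. So the $u_a$ are the local weights of a singular metric on $N^*$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The main step is to control the current of Proposition \ref{current} along the intersections of the components of $E$.

\begin{proposition}\label{weights}
Let $E=E_1\cup\dots\cup E_s$ be a compact snc divisor, not necessarily connected, in a complex manifold $Y$. Let $F$ be a formal map along $E$ which diverges at some point. Then for all real numbers $b_1,\dots,b_s>0$ there is an index $i$ such that
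\begin{itemize}
\item $F$ diverges at every point of $E_i$;
\item the class $-\big(\sum_j b_jE_j\big)|_{E_i}$ is psef.
\end{itemize}
\end{proposition}

\begin{proof}
Choose finitely many charts $\Omega_a$ of $Y$, each one a polydisc of radius $2$, with the following properties. The open unit polydiscs cover $E$. Every nonempty $E_i\cap\Omega_a$ is a coordinate hyperplane. The set $F(E\cap\Omega_a)$ lies in an open subset of the target which is embedded as a closed subspace of an open set of $\bC^{p_a}$.

If $E_i\cap\Omega_a=\{w=0\}$ and $z$ denotes the other coordinates, then $F$ has an expansion
\[
f^i_a=\sum_{k\geq0}f^i_{a,k}(z)w^k
\]
with coefficients holomorphic on $E_i\cap\Omega_a$. For fixed $i$, these series form a formal atlas on $(E_i,\cO(E_i)|_{E_i})$. Indeed, in (A3) we take for $(\Phi_1,\Phi_2)$ the coordinate change on $Y$, and for $\Phi_3$ a local holomorphic extension of the transition map between the two embeddings of the target. Let $K^i_a$ be the intersection of $E_i$ with the closed unit polydisc of $\Omega_a$, and put $m^i_k=\max_a\sup_{K^i_a}|f^i_{a,k}|$.

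\medskip

\noindent $\bullet$ {\bf Step one.} \emph{Choice of the component.} For $t>0$ define
\[
\Lambda(t)=\max\Big(\{1\}\cup\big\{(m^j_l)^{b_j/(l-2)}:\ 1\leq j\leq s,\ 3\leq l\leq b_jt\big\}\Big).
\]
This function is nondecreasing. If it were bounded, the $m^j_l$ would grow at most exponentially in $l$, and $F$ would converge at every point. So $\Lambda(t)\to\infty$. Set
\[
\lambda^j_k=\Lambda(k/b_j)^{1/b_j}.
\]
By construction $m^j_k\leq(\lambda^j_k)^{k-2}$ for all $j$ and all $k\geq3$.

If the maximum defining $\Lambda(t)$ is attained at $(j,l)$, then $\Lambda(l/b_j)=\Lambda(t)$, and hence $m^j_l=(\lambda^j_l)^{l-2}$. Since $\Lambda$ is unbounded, this occurs for infinitely many pairs $(j,l)$. We fix an index $i$ which appears in infinitely many of them, and we write $\lambda_k=\lambda^i_k$.

Proposition \ref{current} now applies on $E_i$. It provides psh indicators $u_a\not\equiv-\infty$ and a closed positive current $T=dd^cu_a$ in the class $-E_i|_{E_i}$. If $F$ converged at a point of $E_i$, then we would have $|f^i_{a,k}|\leq C^{k+1}$ near this point, and $u_a$ would be $-\infty$ on an open set. This is impossible, so $F$ diverges at every point of $E_i$.

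\medskip

\noindent $\bullet$ {\bf Step two.} \emph{For $j\neq i$, the Lelong numbers of $T$ along $E_i\cap E_j$ are at least $b_j/b_i$.} We work in a chart $\Omega_a$ with coordinates $(\zeta,x,w)$, where $E_i=\{w=0\}$ and $E_j=\{x=0\}$. Write
\[
f^i_{a,k}(\zeta,x)=\sum_{l\geq0}c_{kl}(\zeta)x^l .
\]
The function $c_{kl}$ is also the coefficient of $w^k$ in $f^j_{a,l}(\zeta,w)$. The Cauchy inequality on $E_j$ therefore gives
\begin{equation}\label{corner}
|c_{kl}(\zeta)|\leq m^j_l\qquad\text{for }|\zeta|\leq1 .
\end{equation}
Fix $0<\theta<b_j/b_i$ and put $\eta=\theta b_i/b_j<1$. If $l\leq\theta k$, then $l/b_j\leq k/b_i$, and so
\[
m^j_l\leq C\,\Lambda(k/b_i)^{l/b_j}\leq C\lambda_k^{\eta k},
\]
where the constant accounts for $l\leq2$. Let $q_k=\sum_{l\leq\theta k}c_{kl}x^l$. By \eqref{corner},
\[
\delta_k:=\lambda_k^{-(k-2)}\sup_{K^i_a}|q_k|\leq C(\theta k+1)\,\lambda_k^{2-(1-\eta)k}.
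\]
As $\lambda_k\to\infty$, we get $\delta_k^{1/k}\to0$.

The difference $f^i_{a,k}-q_k$ vanishes to order greater than $\theta k$ along $\{x=0\}$, and it is bounded by $(1+\delta_k)\lambda_k^{k-2}$ on $K^i_a$. The Schwarz lemma in the variable $x$ yields
\[
\frac{|f^i_{a,k}|}{\lambda_k^{k-2}}\leq(1+\delta_k)|x|^{\theta k}+\delta_k\qquad\text{on }K^i_a .
\]
By \eqref{limsup}, we have $u_a\leq\theta\log|x|$ on the interior of $K^i_a$. These interiors cover $E_i$, and the claim follows by letting $\theta\to b_j/b_i$.

\medskip

\noindent $\bullet$ {\bf Step three.} \emph{Conclusion.} The divisors $E_i\cap E_j$ of $E_i$, for $j\neq i$, have no common component. By Step two and Proposition \ref{facts}(ii), the current
\[
b_iT-\sum_{j\neq i}b_j[E_i\cap E_j]
\]
is positive. Its class is $-(\sum_jb_jE_j)|_{E_i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ be a divergent formal map along $A$, and let $\pi:Y\to X$ be any log resolution. We have to construct a nonzero effective divisor satisfying \eqref{antipsef}.

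By Lemma \ref{descent}, the map $F\circ\pi$ diverges at some point of $E$. We replace $E$ by the connected component of this point, and denote the irreducible components again by $E_1,\dots,E_s$. For every nonempty $J\subset\{1,\dots,s\}$, the map $F\circ\pi$ induces a formal map along $E_J=\bigcup_{j\in J}E_j$ with the same Taylor series. Proposition \ref{weights}, applied to a single component, shows that divergence at one point of $E_j$ implies divergence at all its points. Since $E$ is connected, $F\circ\pi$ diverges at every point of $E$.

Consider the sets
\[
C_i=\Big\{d\in\bR_{\geq0}^s:\ \sum_j d_j=1,\ \ -\Big(\sum_jd_jE_j\Big)\Big|_{E_i}\text{ is psef}\Big\}.
\]
They are closed by Proposition \ref{facts}(i). By Proposition \ref{weights} applied to $E_J$, the relative interior of the face spanned by $(e_j)_{j\in J}$ is contained in $\bigcup_{j\in J}C_j$. Hence so is the whole face. Lemma \ref{kkm} gives a point $d\in\bigcap_iC_i$, and $D=\sum d_iE_i$ is the required divisor. This proves the first assertion.

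A formal isomorphism from $(X,A)$ to $(X',A')$ is in particular a formal map to $X'$, so it is induced by a holomorphic map $G$. At every point of $A$, the map $G$ induces an isomorphism of completed local rings, so it is a local biholomorphism there. Being injective on the compact set $A$, it is injective near $A$.
\end{proof}

\section{Numerically concave sets, and optimality}

We first give a criterion for numerical concavity which involves only the normalized blow-up. A line bundle on an irreducible compact complex space is called psef if its pull-back to a desingularization is psef.

\begin{proposition}\label{blowup}
Let $\mathcal J$ be a coherent ideal with zero set $A$. Let $X'\to X$ be its normalized blow-up, and write $\mathcal J\cO_{X'}=\cO(-B')$. If there is no irreducible component of $B'$ on which $\cO(-B')$ is psef, then $A$ is numerically concave. More precisely, every log resolution which factors through $X'$ has the property required in Definition \ref{concave}.
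\end{proposition}

\begin{proof}
The argument is a version of the negativity lemma. Let $\mu:Y\to X'$ be the factorization and let $B=\mu^*B'=\sum b_iE_i$, so that all $b_i>0$. Suppose that $D\neq0$ is effective and satisfies \eqref{antipsef}. By Lemma \ref{support}, we may work near a connected component of $E$ on which all $d_i$ are positive. Set
\[
t=\min_i d_i/b_i>0,\qquad R=D-tB\geq0,\qquad J=\{i:\ d_i=tb_i\}.
\]
For $i\in J$ the divisor $R|_{E_i}$ is effective, so $-tB|_{E_i}=(R-D)|_{E_i}$ is psef. By hypothesis, $E_i$ is not the strict transform of a component of $B'$. Since $X'$ is normal, this means that $\dim\mu(E_i)<\dim E_i$.

Let $S$ be maximal for inclusion among the sets $\mu(E_i)$, $i\in J$. For $x\in S$, the fiber $\mu^{-1}(x)\subset E$ is connected. It meets a component with index in $J$, and it meets the strict transform of a component of $B'$, whose index is not in $J$. So it meets $E_p\cap E_q$ for some $p\in J$ and $q\notin J$. As $S$ is irreducible and maximal, there is one such pair with $\mu(E_p\cap E_q)=\mu(E_p)=S$.

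Fix a positive current in the class $-D|_{E_p}$. By the theorems of Sard and Fubini, almost every fiber of $E_p\to S$ is smooth and has no component contained in the polar set of this current or in the support of $R$. Let $\Gamma$ be a connected component of such a fiber which meets $E_q$. Then $-D|_\Gamma$ is psef and $\cO(B)|_\Gamma$ is trivial, so $-R|_\Gamma$ is psef. But $R|_\Gamma$ is a nonzero effective divisor, which contradicts Proposition \ref{facts}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
(a) We apply Proposition \ref{blowup} to the ideal of the local complete intersection. Let $N$ be its normal bundle. The exceptional divisor of the blow-up is $\bP(N^*)$. So every component of $B'$ is finite and surjective over $P=\bP(N^*|_V)$ for some irreducible component $V$ of $A$, and $\cO(-B')$ is the pull-back of $\xi=\cO_P(1)$.

The variety $V$ is projective, since $\det N$ is ample. Choose an ample line bundle $L$ on $V$ such that $\xi+L$ is ample on $P$. If the pull-back of $\xi$ were psef, then $k\xi+L$ would be big on $P$ for every $k\geq1$, because bigness can be tested after a generically finite pull-back. Hence $S^{mk}N^*\otimes L^m$ would have a nonzero section on $V$ for some $m=m(k)\geq1$. For $k$ large, the $\mathbb Q$-twisted bundle $N\langle-\frac1kL\rangle$ is ample, and so is $S^{mk}N\otimes L^{-m}$, cf.\ \cite[Section 6.2]{Laz}. The dual of an ample bundle has no nonzero section on a variety of positive dimension, so we have a contradiction.

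\smallskip

(b) Take for $Y$ the blow-up of $A$. Then $E=\bP(N^*_{A/X})$ is irreducible and $-E|_E=\cO(1)$.

\smallskip

(c) Take a log resolution by point blow-ups, and suppose that $D\neq0$ is effective and satisfies \eqref{antipsef}. Then $D\cdot E_i\leq0$ for all $i$, and all $d_i$ are positive by Lemma \ref{support}. For real numbers $x_i$ we get
\[
\Big(\sum_i x_id_iE_i\Big)^2=\sum_ix_i^2d_i\,D\cdot E_i-\sum_{i<j}(x_i-x_j)^2d_id_j\,E_i\cdot E_j\leq0 .
\]
Pull-back preserves self-intersection, so the intersection matrix of $A$ is negative semi-definite, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(1) On the projective manifold $P=\bP(N^*)$ there is a line bundle $G$ such that $G\otimes M$ has a nonzero section for every psef line bundle $M$. This follows from Siu's uniform global generation theorem \cite{Siu}. Write $G=\cO_P(r)\otimes L$, where $L$ comes from $A$, and take for $M$ the powers of $\cO_P(1)$. We obtain nonzero sections $s_k\in H^0(A,S^kN^*\otimes L)$ for all large $k$.

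We view $s_k$ as a map $N\to L$ which is homogeneous of degree $k$ on the fibers. Choose $v\in N$ at which no $s_k$ vanishes, and rescale so that $|s_k(v)|=k^k$. Then $\sum s_k$ is a formal map along the zero section to the total space of $L$, and it diverges on the line $\bC v$.

\smallskip

(2) Let $A_i$ be the components of $A$. By the Perron--Frobenius theorem, the largest eigenvalue of $(A_i\cdot A_j)$ is simple and has a positive eigenvector. If this eigenvalue is zero, the eigenvector can be chosen rational. If it is negative, we approximate the eigenvector by a rational vector. In both cases we find $D=\sum d_iA_i$ with positive integers $d_i$ such that $D\cdot A_i\leq0$ for all $i$.

Small discs transverse to the $A_i$ define a line bundle near $A$ which is ample on the scheme $D$. Let $L$ be a high power of it. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, we have $H^1(D,L\otimes M)=0$ for all nef line bundles $M$ on $D$. By Riemann--Roch, we may also assume that $H^0(D,L\otimes M)\neq0$ for all such $M$. Taking $M=\cO(-kD)|_D$, we see that the restriction maps
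\[
H^0((k+1)D,L)\longrightarrow H^0(kD,L)
\]
are surjective and not injective. So for every $k\geq1$ there is a formal section $s_k$ of $L$ along $A$ which vanishes on $kD$ but not on $(k+1)D$.

There are an index $i$ and an infinite set $\mathcal K$ such that, for $k\in\mathcal K$, the vanishing order $n_k$ of $s_k$ along $A_i$ satisfies $kd_i\leq n_k<(k+1)d_i$. Take a chart near a smooth point of $A$ in which $A_i=\{w=0\}$ and $L$ is trivial. Choose a point $x\in A_i$ of this chart at which the coefficient of $w^{n_k}$ in $s_k$ is nonzero for all $k\in\mathcal K$. In a formal sum $\sum_{k\in\mathcal K}c_ks_k$, the terms of index greater than $k$ do not contribute to the coefficient of $w^{n_k}$. We can therefore choose the constants $c_k$ inductively so that this coefficient has modulus at least $n_k^{n_k}$ at $x$. The resulting formal section diverges.
\end{proof}

\section{Algebraicity of formal germs}

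Let $A$ be a submanifold of a complex manifold $X$. A \emph{formal submanifold} $\wh S$ along $A$ is an ideal sheaf of the completion of $\cO_X$ along $A$ which has the following local form. There are coordinates $(z,w,y)$ with $A=\{w=0,\,y=0\}$ in which the ideal is generated by the components of $y-f(z,w)$. Here $f=\sum_{k\geq1}f_k(z,w)$, and $f_k$ is a homogeneous polynomial of degree $k$ in $w$, with coefficients holomorphic on an open set independent of $k$. The equation $y=f_1(z,w)$ defines the subbundle $N_{A/\wh S}\subset N_{A/X}$. We say that $\wh S$ \emph{converges} if all these series converge near $A$. Their graphs then glue to a germ of submanifold along $A$.

\medskip

We will use the following result of Ou \cite{Ou}, in the form given in \cite[Proposition 4.1]{CP}. It rests on Demailly's mass concentration method.

\begin{theorem}\label{ou}
Let $(M,\omega)$ be a compact connected K\"ahler manifold. Let $S\subset M$ be a connected, locally closed, Zariski dense submanifold with $\dim S<\dim M$, and let $x\in S$. Then for every $m>0$ there is an $\omega$-psh function $\varphi$ on $M$ with analytic singularities such that $\nu(\varphi|_S,x)\geq m$.
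\end{theorem}

\noindent The next statement extends the criterion of \cite{Ou} and \cite[Theorem 1.3]{CP} to reducible divisors. As in those papers, we subtract the divisorial part of a current and then restrict it.

\begin{proposition}\label{algebraic}
Let $E=\bigcup E_i$ be a compact snc divisor in a connected complex manifold $Y$, such that no nonzero effective $\bR$-divisor supported on $E$ satisfies \eqref{antipsef}. Let $g:Y\to Z$ be a holomorphic map to a compact K\"ahler manifold which is an immersion at some point of $E$. Then the Zariski closure of $g(Y)$ has dimension $\dim Y$.
\end{proposition}

\begin{proof}
Suppose that the Zariski closure has larger dimension. Let $(M,\omega)$ be a K\"ahler desingularization of it, and let $h:Y\dashrightarrow M$ be the induced meromorphic map. It is holomorphic outside an analytic set of codimension at least two. So we can choose a point $y_0$ lying on exactly one component of $E$, say $E_1$, at which $h$ is a holomorphic immersion. The image of a small ball around $y_0$ is Zariski dense in $M$. Theorem \ref{ou} provides $\omega$-psh functions $\varphi_m$ with analytic singularities such that $\nu(\varphi_m\circ h,y_0)\geq m$, and $\varphi_m\circ h\not\equiv-\infty$ by Zariski density.

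The currents $T_m=h^*(\omega+dd^c\varphi_m)$ extend across the indeterminacy set to closed positive currents on $Y$. They all lie in one class $\beta$, namely that of $h^*\omega$. Let $d_{m,i}$ be the generic Lelong number of $T_m$ along $E_i$, and let $D_m=\sum_id_{m,i}E_i$. Since $\varphi_m$ has analytic singularities, the positive current $T_m-[D_m]$ has bounded potentials near a general point of each $E_i$. It therefore restricts to a positive current $T_{m,i}$ in the class $(\beta-D_m)|_{E_i}$, and
\[
\nu(T_{m,1},y_0)\geq m-d_{m,1}.
\]
By Proposition \ref{facts}(i), the sequence $(D_m)$ is unbounded. Along a subsequence, $\sum_id_{m,i}\to\infty$ and $D_m/\sum_id_{m,i}$ converges to a nonzero effective divisor $D$. The psef cones are closed, so $D$ satisfies \eqref{antipsef}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{germs}]
Put $N=N_{A/\wh S}$, and assume first that $N$ has rank one. The local series $f_a$ which define $\wh S$ form a formal atlas on $(A,N)$, the maps $\Phi$ in (A3) being the coordinate changes of $X$. Choose compact sets $K_a$ and define $m_k$ as before Proposition \ref{current}. Set
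\[
\lambda_k=\max\big(\{1\}\cup\{m_l^{1/(l-2)}:3\leq l\leq k\}\big).
\]
If $\wh S$ diverges, then $\lambda_k\to\infty$. Moreover $m_k\leq\lambda_k^{k-2}$ for $k\geq 3$, with equality whenever $\lambda_k>\lambda_{k-1}$. Proposition \ref{current} then shows that $N^*$ is psef, contrary to the hypothesis.

In general, let $X'\to X$ be the blow-up of $A$. Replacing $y$ by $y-f_1(z,w)$, we may assume that $f_1=0$ in each chart. In the chart of $X'$ given by $w=\tau(1,v)$ and $y=\tau\eta$, the pull-back of the ideal of $\wh S$ is $\tau$ times the ideal defined by
\begin{equation}\label{strict}
\eta=\sum_{k\geq2}f_k\big(z,(1,v)\big)\,\tau^{k-1}.
\end{equation}
The same holds in the charts attached to the other coordinates of $w$. Since $\tau$ is an equation of the exceptional divisor, these local ideals glue to a formal submanifold $\wh S'$ of $X'$ along $\bP(N^*)$. The conormal bundle of $\bP(N^*)$ in $\wh S'$ is the line bundle $\cO(1)$, so $\wh S'$ converges by the first case.

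By compactness, the coefficients in \eqref{strict} are then bounded by $C^k$ for $|v|\leq1$, locally uniformly in $z$. The Cauchy inequalities in $v$ give the same bound for all the coefficients of $f_k$. Hence $\wh S$ converges to a germ of submanifold $S$.

If $X$ is compact K\"ahler, then so is $X'$. We apply Proposition \ref{algebraic} to a connected representative of the strict transform of $S$, with $E=\bP(N^*)$, and we take the image in $X$ of its Zariski closure.
\end{proof}

\begin{cor}\label{graph}
Let $X$ and $Z$ be compact connected K\"ahler manifolds, and let $A\subset X$ be connected and as in Corollary \ref{cases}. Then every formal map along $A$ to $Z$ converges, and the graph of its sum near $A$ lies in a closed analytic subset of $X\times Z$ of dimension $\dim X$.
\end{cor}

\begin{proof}
In the proof of Corollary \ref{cases}, the log resolution $\pi:Y\to X$ can be chosen to be a composition of blow-ups with smooth centers. Then $Y$ is compact K\"ahler and $E$ is connected. Let $G$ be the sum of the formal map. We apply Proposition \ref{algebraic} to the embedding $y\mapsto(y,G(\pi(y)))$ of a connected neighborhood of $E$ in $Y\times Z$, and we project to $X\times Z$.
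\end{proof}

\noindent We have proved a converse to Theorem \ref{main} only in the two situations of Theorem \ref{sharp}, and we leave the following question open.

\begin{question}
Let $A$ be a connected, proper analytic subset of a projective manifold $X$. If every formal map along $A$ converges, is $A$ numerically concave in $X$?
\end{question}

\section{Appendix: descent from a log resolution}

\noindent We use Grauert's comparison theorem \cite{Gra60} in the following form. If $\pi:Y\to X$ is a proper holomorphic map and $\mathfrak m$ is the maximal ideal of $x\in X$, then $\cM=\pi_*\cO_Y$ is coherent, and the $\mathfrak m$-adic completion of its stalk is
\begin{equation}\label{comparison}
\wh{\cM}_x\simeq\varprojlim_k H^0\big(\pi^{-1}(x),\cO_Y/\mathfrak m^k\cO_Y\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{descent}]
For $y\in E$, let $G_y$ be the sum of the Taylor series of $F\circ\pi$ at $y$. It is a germ of holomorphic map to $Z$, because it satisfies the local equations of $Z$ to infinite order. Along each component $E_i$ through $y$, the coefficients of the expansions of $G_y$ and of $F\circ\pi$ have the same Taylor series at $y$. So they agree on a fixed connected neighborhood of $y$ in $E_i$. It follows that $G_y$ induces $G_{y'}$ at all nearby points $y'\in E$. These germs glue to a holomorphic map $G$ defined near $E$.

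Fix $x_0\in A$ and embed a neighborhood of $F(x_0)$ in $\bC^p$. Let $f$ be a component of $F$ and let $g$ be the corresponding component of $G$. The map $G$ is constant on $\pi^{-1}(x_0)$ and $\pi$ is proper. Hence $g$ is a section of $\cM$ on a neighborhood $U$ of $x_0$. As $X$ is reduced, we have $\cO_X\subset\cM$.

Let $x\in A\cap U$, and let $f_k\in\cO_{X,x}$ represent $f$ modulo $\cI^k$. At every point of $\pi^{-1}(x)$, the Taylor series of $g-\pi^*f_k$ lies in the ideal generated by $\cI^k$. By faithful flatness of completion, $g-\pi^*f_k\in\cI^k\cO_Y\subset\mathfrak m^k\cO_Y$ along the fiber. By \eqref{comparison}, the germ $g$ equals $\lim f_k\in\wh\cO_{X,x}$ in $\wh\cM_x$. Thus the class of $g$ in $(\cM/\cO_X)_x$ vanishes after completion, and so $g\in\cO_{X,x}$. Moreover
\[
g-f_k\in\cI^k\wh\cO_{X,x}\cap\cO_{X,x}=\cI^k_x .
\]
Therefore $g$ is a holomorphic function near $A\cap U$ which induces $f$.

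The resulting maps to $\bC^p$ satisfy the equations of $Z$, and they agree near $A$ on overlaps, both by Krull's intersection theorem. They glue to a holomorphic map near $A$ which induces $F$.
\end{proof}

\end{document}
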